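\documentclass{amsproc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\setm}{\smallsetminus}

\begin{document}
\title[Secant circles and thickest knots]
{Secant Circles and the Thickest Knots in the Three-Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 57K10. Secondary 53A04, 49Q10.}
\keywords{Knots, quadrisecants, thickness, ideal knots}

\begin{abstract}
We show that a nontrivial knot of positive thickness meets some round circle in five well separated points, and in six unless it is a torus knot or a cable knot. In the unit three-sphere the resulting bounds on thickness are sharp, and they solve the ideal knot problem for the first two knot types. The greatest thickness of a trefoil is exactly $\pi/5$, and every other nontrivial knot is thinner. The greatest thickness of a figure-eight knot is exactly $\pi/6$. Up to congruence there is a unique shortest nontrivial knot of thickness $\pi/5$. It is an orbit of a circle action and has length $2\pi\sqrt6$.
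\end{abstract}
\maketitle

\section{Introduction}

Our knots are simple closed curves in the unit sphere $S^3\subset\R^4=\C^2$. The distance $d$ is spherical, and all balls and circles are round. The \emph{thickness} $\tau(K)$ of a knot is the supremum of the numbers $r$ such that each point at distance less than $r$ from $K$ has a unique nearest point on $K$. It is the radius of the largest embedded normal tube about $K$.

Lower bounds in geometric knot theory often come from secants. By work of Pannwitz~\cite{Pann}, Morton and Mond~\cite{MM} and Kuperberg~\cite{Kup}, a nontrivial tame knot in $\R^3$ has four collinear points. Denne~\cite{Den} proved that they can be found in alternating order. With Diao and Sullivan~\cite{DDS} she deduced that tying a knot takes at least $15.66$ diameters of rope, while numerically tightened trefoils use about $16.37$. Exact optimizers are known for certain links with planar components~\cite{CKS}. To our knowledge, however, no exact optimal value or shape has been established for any nontrivial knot, in $\R^3$ or in $S^3$.

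The sphere has a length scale of its own, so there one can simply ask for the thickest curve of a given knot type. Kusner~\cite{Kus} studied this question and gave the upper bound $\pi/4$, which is the thickness of the Hopf link (see also~\cite{Ge}). Gerlach~\cite{Ger} developed the theory of these \emph{ideal knots in $S^3$}. He proved that they exist, and proposed an explicit torus curve as a candidate for the thickest trefoil. We solve the problem for the trefoil and for the figure-eight knot. Let $K_0$ be the trefoil
\[
t\mapsto\Bigl(\sqrt{3/5}\,e^{2it},\ \sqrt{2/5}\,e^{-3it}\Bigr),
\]
and let $K_1$ be the radial projection to $S^3$ of the curve
\[
\eta(t)=\bigl(\sqrt3\cos3t,\ \sqrt3\sin3t,\ 2\sqrt2\sin2t,\ 2\sin4t\bigr).
\]

\begin{maintheorem}
Let $K$ be a nontrivial knot in $S^3$.
\begin{enumerate}
\item We have $\tau(K)\le\pi/5$, and equality implies that $K$ is a trefoil. The trefoil $K_0$ has thickness $\pi/5$.
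\item If $\tau(K)=\pi/5$, then $K$ has length at least $2\pi\sqrt6$, with equality if and only if $K$ is congruent to $K_0$.
\item If $K$ is neither a torus knot nor a cable knot, then $\tau(K)\le\pi/6$. The curve $K_1$ is a figure-eight knot of thickness $\pi/6$.
\end{enumerate}
\end{maintheorem}

Part (3) covers all hyperbolic knots and all composite knots. The Euclidean ropelength of the trefoil is a different problem, which we do not settle.

The upper bounds come from replacing secant lines by secant circles. Through every point of $K$ we find a circle containing five points of $K$ at mutual distance at least $2\tau(K)$. Under the hypothesis of (3), some circle contains six such points. No circle in $S^3$ is longer than $2\pi$, and this gives the constants.

Sending a point of the knot to infinity turns a five-point circle into a quadrisecant of a long knot. Budney, Conant, Scannell and Sinha~\cite{BCSS} counted such quadrisecants with signs to obtain the second Conway coefficient, and Flowers~\cite{Flo} recast their count in terms of circles. These counts give existence when that coefficient is nonzero. To reach all knots we use the knot group, following the idea of an essential secant from~\cite{Kup,Den,DDS}. Our bookkeeping uses colored diagrams and cocycle weights in the manner of~\cite{CJKLS}, starting from a cocycle of the kind Eisermann~\cite{Eis} used to detect the longitude. The new step is to correct this cocycle so that it vanishes on every configuration that could degenerate.

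Section~\ref{sect:gaps} defines essential secant arcs and shows that their points are far apart. Section~\ref{sect:weights} constructs the weights, and Section~\ref{sect:circles} uses them to find five-point and six-point circles. Section~\ref{sect:structure} describes the knots of thickness $\pi/5$. Section~\ref{sect:examples} bounds the thickness of $K_0$ and $K_1$ from below. The Main Theorem is assembled in Section~\ref{sect:main}.

\section{Gaps and essential secant arcs}\label{sect:gaps}

Fix an oriented nontrivial knot $K$ and a number $0<r<\pi/2$ with $r\le\tau(K)$. We use the standard consequences of positive thickness~\cite{Fed,CKS,Ger}. The curve $K$ is $C^{1,1}$. Its open normal disks of radius $r$ are disjoint and fill an open solid torus $U$. A geodesic leaving $K$ normally realizes the distance to $K$ up to length $r$.

Let $L$ be the length of $K$, and identify $K$ with $\R/L\Z$. Put $X=S^3\setm K$ and $N=U\setm K$. With a base point $*\in N$, let $G=\pi_1(X)$ and $P=\pi_1(N)$. Since $K$ is nontrivial, $P\cong\Z^2$ is a subgroup of $G$. Let $m\in P$ be the meridian, and let $\chi:P\to\pi_1(U)=\Z$ be the degree along $K$.

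\begin{definition}
Let $\alpha$ be a path in $S^3$ with endpoints on $K$. A \emph{gap} of $\alpha$ is its restriction to a component of $\alpha^{-1}(X)$. Lift the gap to the universal cover of $X$. It is \emph{inessential} if both ends of the lift lie in the same component of the preimage of $N$, and \emph{essential} otherwise.
\end{definition}

\begin{lemma}\label{lem:ball}
Let $D$ be a closed ball of radius at most $r$ with center in $U$. Then $K\cap D$ is connected, and every gap lying in $D$ is inessential.
\end{lemma}

\begin{proof}
Consider the distance from the center as a function on $K$. A critical point in $D$ is the foot of a normal segment of length at most $r$, so it is the unique nearest point. Hence $K\cap D$ is empty, a point, or a single arc on which this distance has one minimum and no other critical point. Such an arc is unknotted in $D$, so paths in $D\setm K$ can be pushed into a thin neighborhood of it. If $K\cap D$ is a point, the radius is less than $r$, and we enlarge $D$ slightly.
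\end{proof}

\begin{lemma}\label{lem:near}
Let $y,z\in K$ with $0<d(y,z)<2r$, and let $D$ be the closed ball with diameter $yz$. Then $D$ contains an arc of $K$ from $y$ to $z$. On any circle through $y$ and $z$, one of the two arcs from $y$ to $z$ lies in $D$ and has no essential gap.
\end{lemma}

\begin{proof}
The shorter arc of the circle lies in $D$. Now apply Lemma~\ref{lem:ball}.
\end{proof}

The next lemma shows that essential gaps cannot disappear in a limit. We will also apply it to subpaths with endpoints on $K$.

\begin{lemma}\label{lem:limit}
Let paths $\alpha_n$ with endpoints on $K$ converge uniformly to $\alpha$. If $\alpha$ has no essential gap, or exactly one, then the same is true of $\alpha_n$ for large $n$.
\end{lemma}

\begin{proof}
Only finitely many gaps of $\alpha$ leave the $r/2$-neighborhood of $K$. In each of them choose a compact parameter interval outside which it stays in this neighborhood. For large $n$, the path $\alpha_n$ lies in $U$ outside these intervals. On each interval it is homotopic to $\alpha$ in $X$, with endpoints moving in $N$. So the gaps of $\alpha_n$ are concatenations of these pieces with paths in $N$. Adding an inessential piece to a gap does not change whether it is essential.
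\end{proof}

We also need a known fact about peripheral subgroups (compare~\cite{Sim,HW}).

\begin{lemma}\label{lem:annulus}
Let $g\in G$.
\begin{enumerate}
\item If $gm^kg^{-1}\in P$ for some $k\ne0$, then $g$ commutes with $m$.
\item If $K$ is neither a torus knot nor a cable knot and $g\notin P$, then $P\cap g^{-1}Pg\subset\langle m\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (1) is clear for $g\in P$. Suppose $g\notin P$ and $1\ne h\in P\cap g^{-1}Pg$. This gives an essential singular annulus in the knot exterior. By the characteristic submanifold theorem~\cite{JS}, it can be homotoped into a Seifert piece $M$ containing the boundary, so $g\in\pi_1(M)$. The piece $M$ is a torus knot space, a cable space or a composing space, and $K$ is accordingly a torus, cable or composite knot. In the last case the fiber class $f$ is $m^{\pm1}$.

In each case $f$ is central in $\pi_1(M)$. The quotient by $\langle f\rangle$ is a Fuchsian group in which $P/\langle f\rangle$ is maximal parabolic, and hence malnormal. Thus $h\in\langle f\rangle$, which proves (2). If $h=m^k$, then $f=m^{\pm1}$ because both are primitive in $P$. This proves (1).
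\end{proof}

Let $\Omega$ be the space of circular arcs from $a$ to $x$, where $x\in K$ and $a\in[x+r,x+L-r]\subset K$. Such an arc is determined by its endpoints and its initial direction, so
\[
\Omega\cong(\R/L\Z)\times[r,L-r]\times S^2 .
\]
We regard $a$ and $x$ as homotopic maps from $\Omega$ to $\R/L\Z$.

\begin{definition}
An arc $\alpha\in\Omega$ is \emph{essential} if it passes in order through points $y_0=a,y_1,y_2,y_3,y_4=x$ of $K$ with the following properties.
\begin{itemize}
\item[(E1)] Each component of $K\setm\{a,x\}$ contains at least one of $y_1,y_2,y_3$.
\item[(E2)] There is an essential gap of $\alpha$ between $y_i$ and $y_{i+1}$, except possibly when these two points lie in different components of $K\setm\{a,x\}$. In particular there is one for $i=0$ and one for $i=3$.
\end{itemize}
The set of essential arcs is denoted $Z$.
\end{definition}

\begin{lemma}\label{lem:far}
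The five points of an essential arc are at mutual distance at least $2r$. The set $Z$ is compact and disjoint from $\partial\Omega$.
\end{lemma}

\begin{proof}
Call two points \emph{far} if their distance is at least $2r$. We apply Lemma~\ref{lem:near} to $K$ and to the circle containing $\alpha$. Let $1\le i,j\le3$.

Both arcs of the circle from $y_i$ to $a$ contain an essential gap, so $y_i$ is far from $a$. Likewise it is far from $x$. By (E1), both arcs of $K$ from $a$ to $x$ contain a point far from $a$, so $a$ and $x$ are far. If $y_i$ and $y_j$ lie in different components of $K\setm\{a,x\}$, then any arc of $K$ joining them contains $a$ or $x$, so they are far. If $y_i$ and $y_{i+1}$ lie in the same component, then both arcs of the circle between them contain an essential gap, so they are far. Finally, one arc of the circle from $y_1$ to $y_3$ contains $y_2$ and the other contains $a$. Both of these are far from $y_1$, so $y_1$ and $y_3$ are far.

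In a limit of essential arcs the five points therefore stay distinct and keep their order along $K$. Lemma~\ref{lem:limit} shows that the limit is essential. On $\partial\Omega$ we have $d(a,x)\le r$.
\end{proof}

\section{Weights for generic families}\label{sect:weights}

For general position arguments we give $S^3$ a smooth structure in which $K$ is smooth. Let $W$ be a compact oriented $3$-manifold, and let $\Phi:W\times[0,1]\to S^3$ be a family of loops based at $*$. We call the family \emph{generic} if $\Phi$ is smooth near $F=\Phi^{-1}(K)$ and transverse to $K$, and the surface $F$ projects to $W$ in general position. The image of $F$ is then a surface diagram~\cite{CS}, whose only singularities are double arcs, triple points and branch points. Every family can be uniformly approximated by generic ones. The orientations of $K$ and $W$ coorient the sheets and orient the double arcs.

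A loop lying over a double arc meets $K$ twice. It is cut into three pieces with ends in $N$, which we again call gaps.

\begin{proposition}\label{prop:weights}
The double arcs of a generic family can be given integer weights with the following properties.
\begin{enumerate}
\item The weight is zero unless all three gaps are essential.
\item Let $\Sigma\subset W$ be a closed oriented surface in general position, or a component of $\partial W$. Its weighted intersection number with the double arcs is, up to sign, the degree of $\Phi:F\cap(\Sigma\times[0,1])\to K$.
\item The weighted double arcs form a $1$-cycle relative to $\partial W$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Colors.} Let $Q$ be the set of cosets $Pg$, with $G$ acting on the right. For $q=Pg$ put $\hat q=g^{-1}mg$. Each region of the diagram is colored by the class $\rho\in G$ of its loops. For a point of a sheet, take the part of its loop after it meets $K$, and precede this by a path in $N$ from $*$. The result is well defined in $Q$, and is the color of the point.

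When we cross a sheet of color $q$ positively, a meridian is inserted in the loop. So the region color changes from $\rho$ to $\rho\hat q$, and the color of any lower sheet changes from $p$ to $p\hat q$. Here lower means earlier on the loop.

Label a double arc by $(\rho,p,q)$. Here $q$ is the color of the upper sheet, $p$ is the color of the lower sheet on the negative side of the upper one, and $\rho$ is the color of the region on the negative side of both. We can write $\rho=g_1g_2g_3$, $p=Pg_2g_3$ and $q=Pg_3$, where the $g_i$ represent the three gaps. Hence the first, second or third gap is inessential exactly when
\begin{equation}\label{eq:deg}
P\rho=p,\qquad p=q,\qquad\text{or}\qquad q=P,
\end{equation}
respectively.

\emph{The weight.} By Lemma~\ref{lem:annulus}(1), each orbit of $\langle m\rangle$ in $Q$ is either free or a single point $q$ with $\hat q=m$. Choose coset representatives $s(p)\in p$ and a function $\theta:Q\to\Z$ such that, on the free orbits,
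\[
s(pm)=s(p)m,\qquad\theta(pm^{-1})=\theta(p)+1 .
\]
Put $c(p,g)=\chi\bigl(s(p)\,g\,s(pg)^{-1}\bigr)$. Then $c(p,gh)=c(p,g)+c(pg,h)$ and $c(p,m)=c(p,\hat p)=0$. So $J(p,q)=c(p,\hat q)$ satisfies
\begin{equation}\label{eq:J}
J(p,q)=0\ \text{ if }\hat q=\hat p\text{ or }\hat q=m,\qquad J(pm,qm)=J(p,q).
\end{equation}
Let $e(\rho,q)=\theta(q\rho^{-1})\,J(P\rho,q)$, and define the weight by
\[
\psi(\rho,p,q)=J(p,q)+e(\rho,q)-e(\rho\hat p,q)+e(\rho\hat q,p\hat q)-e(\rho,p).
\]

\emph{Property} (1). We check the three cases of \eqref{eq:deg}, using \eqref{eq:J}.

Suppose $P\rho=p$. The last two terms vanish, and $\rho\hat p=m\rho$. If the orbit of $q\rho^{-1}$ is free, then $e(m\rho,q)-e(\rho,q)=J(p,q)$, so $\psi=0$. Otherwise $\hat q=\rho^{-1}m\rho=\hat p$, and every term vanishes.

Suppose $p=q$. Then $J(p,q)=0$ and $p\hat q=p$, so the other terms cancel in pairs.

Suppose $q=P$. Then $\hat q=m$ and the first three terms vanish. The last two cancel because $e(\rho m,pm)=e(\rho,p)$.

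\emph{Property} (2). The sheets cut $\Sigma$ in an oriented link diagram. Call a crossing positive if the lower strand passes to the positive side of the upper one. The upper strand then passes to the negative side of the lower one. Up to an overall sign, the number we want is $\sum\pm\psi$ over all crossings.

Give each edge between consecutive crossings the value $e(\rho,q)$, where $q$ is its color and $\rho$ is the color on its negative side. At each crossing, the four terms of $\pm\psi$ involving $e$ are the values of the outgoing edges minus those of the incoming edges. They cancel in the sum, leaving $\sum\pm J$.

Now follow one component of the link, starting at a point with color $p_0=Pg_0$. Suppose it passes under strands of colors $q_1,\dots,q_n$ with signs $\epsilon_1,\dots,\epsilon_n$, and put $h=\hat q_1^{\epsilon_1}\cdots\hat q_n^{\epsilon_n}$. By the cocycle identity for $c$, these crossings contribute $c(p_0,h)$. On the other hand, carrying $g_0$ continuously around the component shows that $g_0h=\lambda g_0$, where $\lambda\in P$ is a loop in $N$ following the image of the component. Thus $c(p_0,h)=\chi(\lambda)$, which is the degree of this component over $K$.

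\emph{Property} (3). A double arc ending at a branch point has an inessential middle gap, so its weight is zero. A small sphere about a triple point carries three circles, each of which bounds a disk in $F$ and so has degree zero. By (2), the weights entering and leaving the triple point balance.
\end{proof}

\section{Circles through five and six points}\label{sect:circles}

\begin{theorem}\label{thm:five}
The map $x:Z\to\R/L\Z$ has no continuous lift to $\R$. In particular it is onto, so every point of $K$ is an endpoint of an essential arc.
\end{theorem}

\begin{proof}
Suppose that $\xi:Z\to\R$ is a lift. Extend it to a continuous function on $\Omega$ vanishing near $\partial\Omega$. The circle-valued map $x-\xi$ is zero on $Z$. Approximate it by a smooth map, without changing it near $\partial\Omega$, and let $W$ be the preimage of a regular value close to $L/2$. Then $W$ is a compact oriented $3$-manifold disjoint from $Z$. Its boundary consists of two spheres of arcs with fixed endpoints: $\Sigma_0$, where $a=x+r$, and $\Sigma_1$, where $a=x-r$. On $W$ the map $x$ lifts to $\R$, and hence so does $a$.

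Approximate the arcs of $W$ uniformly by families of paths $\Phi_n$ with the same endpoints. We arrange that each path begins and ends with a short normal segment between $K$ and a parallel curve $K_n'\subset N$, and that the middle parts are in general position. Take the base point on $K_n'$. Since $a$ and $x$ lift, the end segments can be replaced, continuously over $W$, by paths along $K_n'$ to the base point. This makes a generic family of loops and does not affect which gaps are essential. So Proposition~\ref{prop:weights} gives weights to the double arcs of $\Phi_n$.

Call a double arc \emph{active} if its weight is nonzero. The arcs of $\Sigma_0$ sweep out $S^3$ with degree $\pm1$. Therefore the active double arcs meet $\Sigma_0$ with total weight $\pm1$.

A path over an active double arc meets $K$ at two interior points and has three essential gaps. For large $n$, both points are at distance greater than $r$ from $a$ and from $x$. Otherwise we could pass to a limit using Lemma~\ref{lem:limit}, and obtain a circle contradicting Lemma~\ref{lem:near}.

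Call a point \emph{forward} if it lies in the open arc of $K$ running positively from $a$ to $x$. Call an active double arc forward if both of its points are. By the previous paragraph this property is constant along the double arc. Moreover, all active double arcs meeting $\Sigma_0$ are forward, and none meeting $\Sigma_1$ is. The weighted double arcs form a cycle with nonzero flux through $\Sigma_0$, so some chain of active double arcs joins $\Sigma_0$ to $\Sigma_1$. Hence there is a triple point where a forward active double arc meets one that is not forward.

The path at this triple point meets $K$ at three interior points $y_1,y_2,y_3$. The two double arcs involve different pairs of them, so exactly two of the $y_i$ are forward. Each of $y_1$ and $y_3$ belongs to at least one of the two pairs. By Lemma~\ref{lem:limit}, the path has an essential gap between $a$ and $y_1$, one between $y_3$ and $x$, and one between the two forward points.

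Let $n\to\infty$ along a subsequence. The $y_i$ stay away from $a$ and $x$, and Lemma~\ref{lem:limit} preserves the essential gaps. The limit is an arc in $W$ satisfying (E1) and (E2). This contradicts $W\cap Z=\emptyset$.
\end{proof}

So the essential arcs wind around the knot. If they never meet a sixth point, their gaps sweep out an essential annulus. The next proof makes this precise.

\begin{theorem}\label{thm:six}
If $K$ is neither a torus knot nor a cable knot, then some circle contains six points of $K$ at mutual distance at least $2r$.
\end{theorem}

\begin{proof}
Suppose not. Then an arc $\alpha\in Z$ has at most one essential gap between $y_i$ and $y_{i+1}$. Indeed, if it had two, choose a point $z\in K$ between them. Each arc of the circle from $z$ to any $y_j$ would contain one of the two gaps. By Lemma~\ref{lem:near}, $z$ would be a sixth point.

Let $\alpha_n\to\alpha$ in $Z$, and pass to a subsequence along which the five points converge. By Lemma~\ref{lem:limit}, for large $n$ the arc $\alpha_n$ has an essential gap between its $i$th and $(i+1)$st points exactly when $\alpha$ does. The proof of that lemma shows that the first essential gap of $\alpha_n$ is a perturbation of that of $\alpha$, possibly extended by inessential pieces.

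For each component $\tilde N$ of the preimage of $N$ in the universal cover of $X$, the normal projection $\tilde N\to K=\R/L\Z$ lifts to $\R$. By Lemma~\ref{lem:annulus}(2), a deck transformation fixing both $\tilde N$ and another component $\tilde N'$ is a power of the meridian of $\tilde N$. It therefore preserves every such lift. So we can choose lifts $\pi_{\tilde N,\tilde N'}:\tilde N\to\R$, one for each ordered pair of distinct components, invariantly under $G$.

Given $\alpha\in Z$, follow it from $a$ until just before the end of its first essential gap. Push this path slightly off $K$, keeping its initial point in the normal disk at $a$. A lift starts at a point $\tilde a$ of some $\tilde N$ and ends in some $\tilde N'\ne\tilde N$. Define $\xi(\alpha)=\pi_{\tilde N,\tilde N'}(\tilde a)$.

Two push-offs differ by meridians inserted before the first essential gap. All earlier gaps are inessential, so these meridians can be moved to the start of the path, where they do not affect $\xi$. Thus $\xi$ is well defined. It is continuous by the second paragraph, and it lifts $a:Z\to\R/L\Z$. Since $a$ is homotopic to $x$, this contradicts Theorem~\ref{thm:five}.
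\end{proof}

\section{The structure of knots of thickness $\pi/5$}\label{sect:structure}

In this section $r=\pi/5$. A \emph{pentagon} will mean a set of five points of $K$ equally spaced on a great circle. A geodesic segment $yz$ of length $2r$ is a \emph{strut} if the closed ball with diameter $yz$ meets $K$ exactly in $\{y,z\}$. A strut is normal to $K$ at both ends.

\begin{lemma}\label{lem:pentagon}
Every point of $K$ belongs to exactly one pentagon, and all edges of this pentagon are struts.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:five} and Lemma~\ref{lem:far}, each $x\in K$ is an endpoint of an essential arc whose five points form a pentagon. Let $yz$ be an edge, and let $D$ be the ball with diameter $yz$.

Suppose $K\cap D\ne\{y,z\}$. We claim that $K\cap D$ contains an arc from $y$ to $z$, and that the edge has no essential gap. If the center of $D$ is in $U$, this is Lemma~\ref{lem:ball}. Otherwise $K$ misses the interior of $D$ and contains a third point $w\in\partial D$. Then $D$ is a limit of balls of radius less than $r$ through $y$ and $w$. By Lemma~\ref{lem:ball}, $K\cap D$ contains an arc from $y$ to $w$, and likewise one from $w$ to $z$. The edge can be pushed close to these arcs through the interior of $D$, which proves the claim.

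By (E1) and (E2), either the edge has an essential gap, or every arc of $K$ from $y$ to $z$ contains another vertex. No other vertex is in $D$. So the edge is a strut.

The midpoint of the edge opposite $x$ is $-x$. Hence exactly two points of $K$ are at distance $r$ from $-x$. Any pentagon containing $x$ contains both of them, which proves uniqueness.
\end{proof}

By compactness and uniqueness, the pentagon through $x$ depends continuously on $x$. Let $\sigma(x)$ be its next vertex along $K$. Then $\sigma$ is a homeomorphism of order five, and $d(x,\sigma x)=2\pi k/5$ for a constant $k\in\{1,2\}$. Put $T=2\pi/5$. Parametrize $K$ by $\gamma:\R/2\pi\Z\to K$, proportionally to the sum of the five images of arclength under the powers of $\sigma$. Then $\gamma$ is Lipschitz and $\gamma(t+T)=\sigma\gamma(t)$.

Let $C_t$ be the great circle of the pentagon through $\gamma(t)$. Orient it so that $\sigma$ rotates the pentagon by $+kT$, and let $\nu(t)$ be its unit tangent at $\gamma(t)$. The vertices are
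\[
\gamma_l=\cos(lT)\,\gamma+\sin(lT)\,\nu,\qquad l\in\Z/5 .
\]
Each $\gamma_l$ is a time shift of $\gamma$. Almost everywhere, the $\gamma_l'$ are perpendicular to the plane of $C_t$, and $\sum_l|\gamma_l'|$ is a positive constant.

Regard $S^3$ as the group of unit quaternions. The unit imaginary quaternions $p=\nu\bar\gamma$ and $q=\bar\gamma\nu$ have period $T$, and $C_t=\{y:py=yq\}$. Call a curve $v$ in $S^3$ \emph{horizontal} if $\bar vv'\perp i$. Choose a horizontal curve $v$ with $vi\bar v=q$, and put $u=\gamma v$. Then $ui\bar u=p$, and $u$ is horizontal because $\gamma'\perp\nu$. Write $\bar uu'=Aj$ and $\bar vv'=Bj$ with $A,B$ complex. We get
\begin{equation}\label{eq:vel}
\gamma_l=ue^{ilT}\bar v,\qquad\gamma_l'=u\bigl(Ae^{-ilT}-Be^{ilT}\bigr)j\bar v .
\end{equation}

\begin{lemma}\label{lem:ratio}
The curve $\gamma$ is $C^1$. After reflecting $K$ if necessary, $A\ne0$ and $|B|\le|A|/5$ everywhere.
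\end{lemma}

\begin{proof}
For $s$ close to $t$, the distances from $\gamma_l(s)$ to $\gamma_{l+1}(t)$ and from $\gamma_l(t)$ to $\gamma_{l+1}(s)$ are at least $2r$. Otherwise Lemma~\ref{lem:near} would give, in the limit, an arc of $K$ in the ball of a strut. It follows that
\[
\bigl(\gamma_l(s)-\gamma_l(t)\bigr)\cdot\bigl(\gamma_{l+1}(s)-\gamma_{l+1}(t)\bigr)\ge0 .
\]
So almost everywhere, for every $l$,
\[
0\le\gamma_l'\cdot\gamma_{l+1}'=(|A|^2+|B|^2)\cos T-2\operatorname{Re}\bigl(A\bar Be^{-i(2l+1)T}\bigr).
\]
For some $l$ the real part is at least $|A||B|\cos(\pi/5)$. Since $\cos(2\pi/5)/\cos(\pi/5)<5/13$, the smaller of $|A|,|B|$ is at most a fifth of the larger.

By \eqref{eq:vel}, the vectors $\gamma_{l-1}'$ and $\gamma_{l+1}'$ are then nonzero, and their angle is bounded away from $0$ and $\pi$. Their directions are continuous because $K$ is a $C^1$ curve. The relation $\gamma_{l-1}'+\gamma_{l+1}'=2\cos T\,\gamma_l'$ now determines the ratios of the five speeds continuously. The sum of the speeds is constant, so $\gamma$ is $C^1$. Thus the same one of $|A|,|B|$ is always the larger. Quaternion conjugation interchanges them.
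\end{proof}

The next lemma is a standard form of the isoperimetric inequality on $S^2$. We include the short proof.

\begin{lemma}\label{lem:hol}
Let $w:[0,1]\to S^3$ be horizontal with constant speed, and suppose $w(1)=w(0)e^{\pm2\pi is}$ with $0\le s\le1/2$. Then its length is at least $2\pi\sqrt{s(1-s)}$. Equality implies $w(t)=c_0e^{\pm2\pi ist}+c_{-1}e^{\pm2\pi i(s-1)t}$ for constant quaternions $c_0,c_{-1}$.
\end{lemma}

\begin{proof}
Expand $w=\sum c_ne^{\pm2\pi i(s+n)t}$. Then $\sum|c_n|^2=1$, and horizontality gives $\sum(s+n)|c_n|^2=0$. If the length is $2\pi\ell$, it follows that
\[
\ell^2=\sum(s+n)^2|c_n|^2=s(1-s)+\sum n(n+1)|c_n|^2 .\qedhere
\]
\end{proof}

Let $2\pi\ell_1$ and $2\pi\ell_2$ be the lengths of $u$ and $v$ over $[0,T]$. By \eqref{eq:vel},
\[
|\gamma_l'|^2=(|A|^2+|B|^2)(1+z_l),
\]
where the five numbers $z_l$ have mean $0$ and mean square $\mu^2/2$, and
\[
|z_l|\le\mu=\frac{2|A||B|}{|A|^2+|B|^2}<\frac25 .
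\]
For $|z|\le2/5$ we have $\sqrt{1+z}\ge1+z/2-z^2/6$. So the square of the mean of the five speeds is at least
\[
(|A|^2+|B|^2)(1-\mu^2/6)\ge|A|^2+|B|^2/3 .
\]
Integrating and using Minkowski's inequality gives
\begin{equation}\label{eq:length}
L\ge10\pi\sqrt{\ell_1^2+\ell_2^2/3}\,.
\end{equation}

The tube $U$ has volume $\pi L\sin^2r$, which is at most $2\pi^2$. Hence $L<6\pi$, so $\ell_1<3/5$ and $\ell_2<1/8$. Write
\[
u(t+T)=u(t)e^{2\pi i\phi_1},\qquad v(t+T)=v(t)e^{2\pi i\phi_2},\qquad|\phi_1|,|\phi_2|\le\tfrac12 .
\]
Then \eqref{eq:vel} and Lemma~\ref{lem:hol} give
\begin{equation}\label{eq:phi}
\phi_1-\phi_2\equiv k/5\pmod1,\qquad|\phi_2|\le2\ell_2^2<1/32 .
\end{equation}

\begin{proposition}\label{prop:trefoil}
The knot $K$ is a trefoil, and $k=2$.
\end{proposition}

\begin{proof}
The circles of distinct pentagons are disjoint. Indeed, a point of such a circle either has a vertex as its unique nearest point on $K$, or is antipodal to a vertex. In both cases it determines the pentagon.

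We now use an idea of Gluck and Warner~\cite{GW}. The circles given by $(p,q)$ and $(\tilde p,\tilde q)$ meet exactly when some rotation takes $q,\tilde q$ to $p,\tilde p$, that is, when $|p-\tilde p|=|q-\tilde q|$. By Lemma~\ref{lem:ratio} and connectedness,
\[
|p(s)-p(t)|>|q(s)-q(t)|\qquad\text{whenever }s\not\equiv t\pmod T .
\]
In particular $p$ is a simple closed curve.

The loop $q$ has length $4\pi\ell_2<\pi$, so it lies in the open hemisphere centered at $q(0)$. Contract it radially to $q(0)$ through loops $q_\lambda$. This contraction does not increase distances, so for each $\lambda$ the circles given by $(p(t),q_\lambda(t))$ remain disjoint. Let $v_\lambda$ be the horizontal lift of $q_\lambda$ starting at $v(0)$. It satisfies $v_\lambda(t+T)=v_\lambda(t)e^{2\pi i\phi(\lambda)}$, where $|\phi(\lambda)|<1/32$ by Lemma~\ref{lem:hol}. The curves
\[
t\mapsto u(t)\,e^{5i(\phi(\lambda)-\phi_2)t}\,\bar v_\lambda(t)
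\]
advance by the angle $kT$ along their circles when $t$ increases by $T$. So they are closed and injective. They are immersed because $|v_\lambda'|<|u'|$. This $C^1$ isotopy shows that $K$ has the knot type of $w(t)=u(t)e^{-5i\phi_2t}$.

View the quaternions as $\C^2$, with scalars acting on the right. Choose unitary coordinates $u=(u_1,u_2)$ in which the simple closed curve $u_1/u_2$, a copy of $p$, winds once positively around $0$. The Hopf torus over this curve is isotopic to the Clifford torus, keeping the coordinate circles fixed. Therefore $w$ is a torus knot of type $(n,n-5)$, where $n$ is the winding number of its first coordinate. Since $w(t+T)=w(t)e^{ikT}$, we have $n\equiv k\pmod5$.

Horizontality of $u$ means that $d\arg u_1=|u_2|^2\,d\arg(u_1/u_2)$. By Stokes' theorem, the integral of this form over $[0,T]$ is $2\pi\omega$, where $\omega\in(0,1)$ is the fraction of the area of $S^2$ on one side of $p$. Thus $n=5\omega-5\phi_2$ lies strictly between $-1$ and $6$, and so $n=k$. The torus knot of type $(1,-4)$ is trivial. Hence $k=2$ and $K$ has type $(2,-3)$.
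\end{proof}

\begin{proposition}\label{prop:shortest}
We have $L\ge2\pi\sqrt6$, with equality only if $K$ is congruent to $K_0$.
\end{proposition}

\begin{proof}
Put $s=|\phi_2|$. By \eqref{eq:phi} with $k=2$, we have $|\phi_1|\ge2/5-s$ and $s<1/32$. Lemma~\ref{lem:hol} gives
\[
\ell_1^2+\frac{\ell_2^2}3\ge\Bigl(\frac25-s\Bigr)\Bigl(\frac35+s\Bigr)+\frac{s(1-s)}3
=\frac6{25}+\frac2{15}s(1-10s)\ge\frac6{25}.
\]
The bound follows from \eqref{eq:length}.

Equality forces $s=0$, $\ell_2=0$ and $\ell_1^2=6/25$. Then $v$ is constant and the five speeds agree, so $u$ has constant speed. By Lemma~\ref{lem:hol}, $u=c_0e^{2it}+c_{-1}e^{-3it}$. Since $|u|=1$, the two coefficients are orthogonal in $\C^2$. Horizontality gives $2|c_0|^2=3|c_{-1}|^2$, so $K$ is congruent to $K_0$.
\end{proof}

\section{Two explicit knots}\label{sect:examples}

For a smooth knot in $S^3$ we use the usual thickness criterion (see~\cite{LSDR,Ger}). We have $\tau\ge r$ if and only if the geodesic curvature $\kappa$ is at most $\cot r$ and every double normal has length at least $2r$.

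\begin{proposition}\label{prop:K0}
The trefoil $K_0$ has length $2\pi\sqrt6$ and thickness $\pi/5$.
\end{proposition}

\begin{proof}
The velocity and acceleration have squared norms $6$ and $42$. This gives the length, and $\kappa^2=42/36-1<\cot^2(\pi/5)$. Two points whose parameters differ by $t$ have inner product $f(t)=\frac35\cos2t+\frac25\cos3t$, and
\[
f'(t)=-\tfrac{12}5\sin(5t/2)\cos(t/2).
\]
The critical values on $(0,2\pi)$ are $\cos(2\pi/5)$, $\cos(4\pi/5)$ and $1/5$. The first is the largest, so the shortest double normal has length $2\pi/5$.
\end{proof}

\begin{proposition}\label{prop:K1}
The curve $K_1$ is a figure-eight knot of thickness at least $\pi/6$.
\end{proposition}

\begin{proof}
Let $\gamma=\eta/|\eta|$. Shifting $t$ by $\pi/2$ acts on $\gamma$ by an isometry. For two parameters $t<u$ put $\sigma=u-t$. Then
\begin{equation}\label{eq:inner}
\eta(t)\cdot\eta(u)=3\cos3\sigma+8\sin2t\sin2u\,(1+2\cos2t\cos2u).
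\end{equation}

{\bf Step 1: Curvature.} With $c=\cos4t$, direct calculation gives
\begin{align*}
H=|\eta|^2&=11-4c-4c^2,\\
\Delta=|\eta\wedge\eta'|^2&=409-252c+276c^2-64c^3,\\
\Gamma=|\eta\wedge\eta'\wedge\eta''|^2&=4(23898-8505c-17073c^2+1680c^3).
\end{align*}
Since $c^3\le c^2$, we have
\[
\Delta-320\ge89-252c+212c^2>0,\qquad\Delta-36H\ge13-108c+356c^2>0 .
\]
Also $\Gamma<10^5$. This is clear for $c\ge0$, and for $c\le0$ we drop the cubic term and complete the square. Now $|\gamma'|^2=\Delta/H^2$ and $\kappa^2=\Gamma H^3/\Delta^3$. Hence
\[
\kappa^2<\frac{10^5}{36^3}<3=\cot^2\frac\pi6,\qquad
\kappa^2|\gamma'|^2<\frac{10^5}{36\cdot320}<9 .
\]

{\bf Step 2: Pairs with $0<\sigma\le\pi/6$.} Fix $t$. By Step 1, the total geodesic curvature over $[t,t+\pi/6]$ is less than $\pi/2$. Let $\delta$ be the distance from $\gamma(t)$, and let $\beta$ be the angle between the curve and the gradient of $\delta$. Initially $\beta=0$, and with respect to arclength $\beta'\le\kappa-\cot\delta\,\sin\beta$. So $\delta$ has positive derivative until it reaches $\pi/2$.

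Suppose it reaches $\pi/2$ at some $u_0<t+\pi/6$. The last factor in \eqref{eq:inner} is at least $1/2$ in this range, so $\sin2t\sin2u_0<0$. By symmetry we may assume $t<0<u_0$. For $0<u\le t+\pi/6$, the $u$-derivative of \eqref{eq:inner} is
\[
-9\sin3\sigma+16\sin2t\,(\cos2u+2\cos2t\cos4u)\le-9\sin3\sigma+8|\sin2t|<0 .
\]
Thus $\delta$ stays at least $\pi/2$ after $u_0$. These pairs give no self-intersection and no double normal shorter than $\pi/2$.

{\bf Step 3: Pairs with $\pi/6\le\sigma\le\pi$.} We show that $2\,\eta(t)\cdot\eta(u)\le|\eta(t)||\eta(u)|$, so that the distance is at least $\pi/3$. Define four numbers in $[-1,3]$ by
\begin{align*}
a&=1+2\cos2\sigma,&y&=1+2\cos2(t+u),\\
p&=1+2\cos4t,&q&=1+2\cos4u,
\end{align*}
and put $n=3-a$ and $v=\sqrt{1+a}$. Then
\[
p+q=n+(a-1)y,\qquad pq=-an-y(n-y).
\]
The second term of \eqref{eq:inner} equals $a^2-y^2$. Also $2\cos3\sigma\le(2-a)v$: equality holds for $\sigma\ge\pi/2$, and for $\pi/6\le\sigma\le\pi/2$ the left side is nonpositive and the right side is nonnegative. Finally, concavity of the square root gives
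\[
|\eta(t)|=\sqrt{12-p^2}\ge\sqrt3\,(2-p^2/9),
\]
and similarly for $|\eta(u)|$. So $27\bigl(|\eta(t)||\eta(u)|-2\,\eta(t)\cdot\eta(u)\bigr)$ is at least
\begin{align*}
E&=324-18(p^2+q^2)+p^2q^2-81(2-a)v-54(a^2-y^2)\\
&=a^2n(n+f)-2an(15+a)\,y+\bigl(R+(n-y)^2\bigr)y^2,
\end{align*}
where
\[
R=72+30a-16a^2>0,\qquad f=\frac{9(7+4v)}{(2+v)(1+v)^2}\ge\frac{15}{2+a}.
\]
The bound on $f$ follows from $(7+4v)/(2+v)\ge7/2$ and $(1+v)^2\le2(2+a)$.

If $ay\le0$, every term of the last expression for $E$ is nonnegative. Otherwise the coefficient of $y^2$ is at least $R'$, where $R'=R$ if $a>0$ and $R'=R+n^2$ if $a<0$. By the discriminant test it suffices to show $(n+f)R'\ge n(15+a)^2$. Multiplying by $2+a$, we see that this follows from
\[
(21+a-a^2)R'-(6+a-a^2)(15+a)^2\ge0 .
\]
For $a>0$ the left side equals
\[
17a(a+4)\bigl(a-\tfrac52\bigr)^2+\bigl(\tfrac{179}4a^2-128a+162\bigr),
\]
and the last quadratic is positive. For $a<0$ it equals
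\[
351+180a-183a^2-10a^3+16a^4,
\]
which is increasing on $[-1,0]$ and has value $14$ at $-1$. Thus $E\ge0$.

Steps 1--3 show that $\gamma$ is embedded with thickness at least $\pi/6$.

{\bf Step 4: Knot type.} The curve is a closed $3$-braid with angular coordinate $3t$. Its strands move on the curve $(\sin\vartheta,\sin2\vartheta)$, up to scaling, with phases $\vartheta=2t$ spaced $2\pi/3$ apart. (This is the lemniscate braid of~\cite{BDFK}.) Project to the coordinate $\sin\vartheta$. In one turn of the braid $\vartheta$ advances by $4\pi/3$, giving four crossings. They occur alternately at phases $\{\pi/6,5\pi/6\}$, where the upper two strands cross with the rising strand in front, and at $\{7\pi/6,11\pi/6\}$, where the lower two cross with the rising strand behind. This is the braid $(\sigma_1\sigma_2^{-1})^2$, whose closure is the figure-eight knot.
\end{proof}

The six points $\gamma(l\pi/3)$ of $K_1$ form a regular hexagon on a great circle, as Theorem~\ref{thm:six} predicts.

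\section{Main Result}\label{sect:main}

\begin{proof}[Proof of the Main Theorem]
We may assume $\tau(K)>0$. Take any $0<r<\pi/2$ with $r\le\tau(K)$. By Theorem~\ref{thm:five} and Lemma~\ref{lem:far}, some circle contains five points at mutual distance at least $2r$. Its length is at least $10r$ and at most $2\pi$. Hence $\tau(K)\le\pi/5$. The rest of (1) and (2) follows from Propositions~\ref{prop:trefoil}, \ref{prop:shortest} and~\ref{prop:K0}.

If $K$ is neither a torus knot nor a cable knot, Theorem~\ref{thm:six} gives $12r\le2\pi$ in the same way. The figure-eight knot is hyperbolic, so this bound applies to it. Proposition~\ref{prop:K1} shows that the bound is attained.
\end{proof}

Stereographic projection preserves circles, and every embedded $C^{1,1}$ curve has positive thickness. So the secant theorems also apply in Euclidean space, where we count lines as circles.

\begin{corollary}
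Let $K$ be a nontrivial $C^{1,1}$ knot in $\R^3$. Through every point of $K$ there is a circle meeting $K$ in at least five points. Unless $K$ is a torus knot or a cable knot, some circle meets it in at least six points.\qed
\end{corollary}

For torus and cable knots other than the trefoil, we have shown only that the thickness is less than $\pi/5$. We do not know whether any of them can be thicker than $\pi/6$.

\begin{thebibliography}{CJKLS}

\bibitem[BDFK]{BDFK} B.~Bode, M.~R. Dennis, D.~Foster and R.~P. King, \emph{Knotted fields and explicit fibrations for lemniscate knots}, Proc. Roy. Soc. A \textbf{473} (2017).

\bibitem[BCSS]{BCSS} R.~Budney, J.~Conant, K.~Scannell and D.~Sinha, \emph{New perspectives on self-linking}, Adv. Math. \textbf{191} (2005), 78--113.

\bibitem[CKS]{CKS} J.~Cantarella, R.~Kusner and J.~M. Sullivan, \emph{On the minimum ropelength of knots and links}, Invent. Math. \textbf{150} (2002), 257--286.

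\bibitem[CJKLS]{CJKLS} J.~S. Carter, D.~Jelsovsky, S.~Kamada, L.~Langford and M.~Saito, \emph{Quandle cohomology and state-sum invariants of knotted curves and surfaces}, Trans. Amer. Math. Soc. \textbf{355} (2003), 3947--3989.

\bibitem[CS]{CS} J.~S. Carter and M.~Saito, \emph{Knotted Surfaces and Their Diagrams}, Amer. Math. Soc., 1998.

\bibitem[Den]{Den} E.~Denne, \emph{Alternating quadrisecants of knots}, arXiv:math/0510561.

\bibitem[DDS]{DDS} E.~Denne, Y.~Diao and J.~M. Sullivan, \emph{Quadrisecants give new lower bounds for the ropelength of a knot}, Geom. Topol. \textbf{10} (2006), 1--26.

\bibitem[Eis]{Eis} M.~Eisermann, \emph{Homological characterization of the unknot}, J. Pure Appl. Algebra \textbf{177} (2003), 131--157.

\bibitem[Fed]{Fed} H.~Federer, \emph{Curvature measures}, Trans. Amer. Math. Soc. \textbf{93} (1959), 418--491.

\bibitem[Flo]{Flo} G.~Flowers, \emph{Satanic and thelemic circles on knots}, J. Knot Theory Ramifications \textbf{22} (2013).

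\bibitem[Ge]{Ge} J.~Ge, \emph{Gehring link problem, focal radius and over-torical width}, arXiv:2102.05901.

\bibitem[Ger]{Ger} H.~Gerlach, \emph{Ideal Knots and Other Packing Problems of Tubes}, Th\`ese no.~4601, EPFL, 2010.

\bibitem[GW]{GW} H.~Gluck and F.~Warner, \emph{Great circle fibrations of the three-sphere}, Duke Math. J. \textbf{50} (1983), 107--132.

\bibitem[HW]{HW} P.~de la Harpe and C.~Weber, \emph{On malnormal peripheral subgroups of the fundamental group of a $3$-manifold}, Confluentes Math. \textbf{6} (2014), 41--64.

\bibitem[JS]{JS} W.~Jaco and P.~Shalen, \emph{Seifert fibered spaces in $3$-manifolds}, Mem. Amer. Math. Soc. \textbf{21} (1979), no.~220.

\bibitem[Kup]{Kup} G.~Kuperberg, \emph{Quadrisecants of knots and links}, J. Knot Theory Ramifications \textbf{3} (1994), 41--50.

\bibitem[Kus]{Kus} R.~Kusner, \emph{On thickness and packing density for knots and links}, Contemp. Math. \textbf{304} (2002), arXiv:math/0203285.

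\bibitem[LSDR]{LSDR} R.~Litherland, J.~Simon, O.~Durumeric and E.~Rawdon, \emph{Thickness of knots}, Topology Appl. \textbf{91} (1999), 233--244.

\bibitem[MM]{MM} H.~R. Morton and D.~M.~Q. Mond, \emph{Closed curves with no quadrisecants}, Topology \textbf{21} (1982), 235--243.

\bibitem[Pan]{Pann} E.~Pannwitz, \emph{Eine elementargeometrische Eigenschaft von Verschlingungen und Knoten}, Math. Ann. \textbf{108} (1933), 629--672.

\bibitem[Sim]{Sim} J.~Simon, \emph{Roots and centralizers of peripheral elements in knot groups}, Math. Ann. \textbf{222} (1976), 205--209.

\end{thebibliography}
\end{document}
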